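\documentclass[11pt,letterpaper]{article}
\usepackage[letterpaper,textwidth=455bp,textheight=650bp,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\hypersetup{hidelinks}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\Ex}{\mathbb E}\newcommand{\Prob}{\mathbb P}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ad}{\operatorname{Ad}}\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diam}{\operatorname{diam}}\newcommand{\Sig}{\operatorname{Sig}}
\newcommand{\Sol}{\mathrm{Sol}}\newcommand{\GG}{\boldsymbol\Gamma}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}\newtheorem{rem}[thm]{Remark}
\theoremstyle{plain}\newtheorem{mainresult}{Theorem}
\renewcommand{\themainresult}{\Alph{mainresult}}
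\newtheorem{maincor}[mainresult]{Corollary}
\title{Groups Sublinearly Bilipschitz Equivalent to a Polycyclic Group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}\maketitle

\begin{abstract}
Every finitely generated group sublinearly bilipschitz equivalent to a polycyclic group is virtually polycyclic, with the same Hirsch length. No rate is imposed on the sublinear error. This extends the recent solution of the Eskin--Fisher--Whyte conjecture from quasi-isometries to all maps inducing bilipschitz homeomorphisms of asymptotic cones. In particular a finitely generated group sublinearly bilipschitz equivalent to $\Sol$ is virtually a lattice in $\Sol$. We also characterize the virtually polycyclic groups as the finitely generated amenable groups that are sublinearly bilipschitz equivalent to a connected Lie group. The proof combines a counting estimate for heights, valid outside an exponentially small set, with an approximate homomorphism to a Lie group and Gleason's commutator inequality.
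\end{abstract}

\section{Introduction}
\subsection{The problem and the main theorem}
Eskin, Fisher and Whyte conjectured that a finitely generated group quasi-isometric to a polycyclic group is virtually polycyclic \cite[Conjecture~1.2]{EFW07}. This was recently proved in \cite{OAI26}. We solve the corresponding problem for sublinear bilipschitz equivalence, in which the additive constant of a quasi-isometry is replaced by an arbitrary sublinear function. To our knowledge the problem was open even for lattices in $\Sol$.

Write $|x|$ for the distance to a base point. A map $\varphi$ between pointed metric spaces is a \emph{sublinear bilipschitz equivalence}, or SBE, if there are a map $\bar\varphi$ in the opposite direction, a constant $L\ge1$ and a nondecreasing function $\kappa(t)=o(t)$ such that
\[
 d(\varphi x,\varphi y)\le L\,d(x,y)+\kappa(|x|+|y|),\qquad d(\bar\varphi\varphi x,x)\le\kappa(|x|),
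\]
and the same holds with $\varphi$ and $\bar\varphi$ exchanged. Cornulier introduced these maps and showed that they are the ones inducing bilipschitz homeomorphisms between all asymptotic cones with fixed base points \cite{Co11,Co19}.

A simply connected Lie group is \emph{real-triangulable} if its adjoint representation is triangular in some real basis. Every connected Lie group is quasi-isometric to such a group \cite{Co08}, and so is every polycyclic group.
\begin{mainresult}\label{thm:A}
Let $\Gamma$ be a finitely generated group that is SBE to a simply connected real-triangulable Lie group $G$. The following are equivalent.
\begin{enumerate}
\item The group $G$ is unimodular.
\item The group $\Gamma$ is amenable.
\item The group $\Gamma$ is virtually polycyclic.
\end{enumerate}
When they hold, the Hirsch length of $\Gamma$ is $\dim G$.
\end{mainresult}
\begin{rem}
One cannot conclude that $\Gamma$ is quasi-isometric to $G$. A nilpotent Lie group is SBE to its associated Carnot group, and Shalom's theorem on Betti numbers gives lattices in such pairs that are not quasi-isometric \cite{Sh04,Co19}.
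\end{rem}

\subsection{Relation to the quasi-isometric recognition theorem}
For quasi-isometries, recognition was proved for $\Sol$ in \cite{EFW13}, for further families in \cite{Pe11,DFX25}, and in general in \cite{OAI26}. The last paper is the closest to ours. It shows that a self quasi-isometry of $G$ acts affinely on heights up to a \emph{bounded} error. This gives a homomorphism from a finite-index subgroup of $\Gamma$ to the height space. Word paths in its kernel have bounded height, so the kernel is locally of polynomial growth.

As is pointed out in \cite[Section~1.3]{OAI26}, a sublinear height bound would not suffice for this deduction. In $\Sol\times\R$, for instance, a path of length $n$ with height error $o(n)$ may have $e^{o(n)}$ possible endpoints. An SBE also fails to provide a uniform quasi-action, and it preserves volumes at scale $r$ only up to a factor $e^{o(r)}$.

We follow \cite{OAI26} in three respects. We use its exponent for the volume reached by paths with prescribed heights, including the form that survives a subexponential loss of measure. We compare this exponent on the two sides of a coarse equivalence. We also finish by passing from elementary amenability to polycyclicity through finiteness and duality. The versions needed here are proved below. The recognition and bounded height theorems of \cite{OAI26} are not used.

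\subsection{Consequences for polycyclic groups and for $\Sol$}
Corollary~\ref{cor:B} shows that virtual polycyclicity and Hirsch length are preserved by SBE among finitely generated groups. Corollary~\ref{cor:C} gives the rigidity of lattices in $\Sol$. Cornulier had proved that polynomial growth is an SBE invariant of groups, which settles the nilpotent case, and that a finitely generated group SBE to a connected Lie group is finitely presented \cite{Co19}. The analogous rigidity question for lattices in semisimple groups is studied by Grayevsky \cite{Gr23}.

\subsection{What replaces bounded height}
We work at a sequence of scales $r$ and allow height errors of order $r$. In return we control paths of length $e^{\eps r}$.

Section~\ref{sec:models} constructs F{\o}lner sets of linear diameter in $\Gamma$. Section~\ref{sec:height} shows that the height increment of a group element has essentially the same size at all but an exponentially small fraction of the points of such a set. Section~\ref{sec:lie} constructs an approximate homomorphism from the balls of radius $O(r)$ to a Lie group. The two results together confine exponentially long paths whose image in that Lie group is bounded. In Section~\ref{sec:escape} we show that commutators of weight about $\eps r$ move exponentially slowly in the Lie group. They therefore generate a virtually nilpotent group, and $\Gamma$ is elementary amenable. Section~\ref{sec:duality} completes the proof.

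Throughout, $\varphi:\Gamma\to G$ is an SBE. The group $G$ has a left-invariant Riemannian metric with balls $B_G(t)$. The group $\Gamma$ has a finite symmetric generating set $S$ with balls $B(t)$. The letter $C$ denotes constants independent of the scale, which may change between occurrences. In both spaces a ball of radius $o(t)$ has size $e^{o(t)}$. We put $a_+=\max(a,0)$.

\section{Lie models and F{\o}lner sets}\label{sec:models}
\subsection{Coordinates on the model}
Let $E$ be the intersection of the lower central series of $G$, and let $p:G\to Q=G/E$ be the projection. Both $E$ and $Q$ are simply connected and nilpotent. Fix a Cartan subgroup $D$. It is nilpotent and $G=ED$.

Choose a basis $v_1,\dots,v_k$ of the Lie algebra $\mathfrak e$ consisting of generalized weight vectors for $D$. Their weights extend to homomorphisms $\alpha_j:G\to\R$ that factor through $p$. The \emph{height} is $h=(\alpha_1,\dots,\alpha_k)$, and its image is a subspace $\mathfrak a\subset\R^k$. For $a\in\mathfrak a$ put $M_av_j=e^{a_j}v_j$. For $d\in D$, the operator $\Ad_d$ on $\mathfrak e$ is the product of $M_{h(d)}$ and a commuting unipotent operator. The norms of the latter and of its inverse are polynomially bounded in the intrinsic length $|d|_D$. The group $G$ is unimodular exactly when $\sum_j\alpha_j=0$. These facts are standard; see \cite[Section~2]{OAI26}.

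By the theorem of Guivarc'h and Osin \cite{Os02},
\begin{equation}\label{eq:distortion}
 1+|y|_G\asymp\log(2+|y|_E)\qquad(y\in E).
\end{equation}
Let $U(t)$ be the intrinsic ball of $E$. For $t\ge1$ its volume is comparable to a fixed power of $t$, and there is a symmetric convex body $\mathsf K(t)\subset\mathfrak e$ with $U(t)\subset\exp\mathsf K(t)\subset U(Ct)$ \cite{Gu73}. This body lies between the Euclidean balls of radii $1$ and $Ct^C$. Write $\mathsf K_Q(t)$ for the corresponding bodies for $Q$.

\begin{lem}\label{lem:model}
\leavevmode
\begin{enumerate}
\item Let $g\in G$ be a product of $N$ elements of length at most $s$, where $s\ge1$. If all initial subproducts have height of norm at most $t$, then $|g|\le C(s+t+\log N+|p(g)|)$.
\item There are compact sets $\mathcal D_t$ with $B_G(t)\subset\mathcal D_t\subset B_G(Ct)$ for $t\ge1$, all convex in one global coordinate system on $G$.
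\item If $G$ is unimodular, then $\vol(\mathcal D_tB_G(t))\le C\vol\mathcal D_t$.
\end{enumerate}
\end{lem}
\begin{proof}
Exponentiating a linear section of the Lie algebras gives a section $\varsigma:Q\to D$. For $d\in D$, the element $d\,\varsigma(p(d))^{-1}\in D\cap E$ has logarithm, and hence $E$-length, polynomially bounded in $|d|_D$. Lifting a geodesic of $Q$ to $D$ and using \eqref{eq:distortion}, we get $|\varsigma(q)|\le C(1+|q|)$.

For (1), the same lifting writes each factor as $yd$ with $|d|_D\le Cs$ and $y\in U(e^{Cs})$. Move the $D$-factors to the right. This conjugates each $y$ by an element of height at most $t$ and $D$-length at most $CNs$. Thus $g=y'\varsigma(p(g))$ with $|y'|_E\le N^Ce^{C(s+t)}$, and \eqref{eq:distortion} applies.

For (2), use the coordinates $(X,X')\mapsto\exp(X)\varsigma(\exp X')$. Let $\mathcal D_t$ be the image of $\mathsf K(e^{C_0t})\times\mathsf K_Q(t)$ with $C_0$ large. Both inclusions follow from \eqref{eq:distortion}.

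For (3), take $q\in\exp\mathsf K_Q(t)$ and $g\in B_G(t)$. The element $\varsigma(q)g\,\varsigma(qp(g))^{-1}\in E$ has $G$-length $O(t)$, so it lies in $U(e^{C_0t})$ for large $C_0$. Hence $\mathcal D_tB_G(t)\subset U(Ce^{C_0t})\varsigma(B_Q(Ct))$. In the unimodular case Haar measure is the product measure in our coordinates, and both factors are doubling.
\end{proof}

\subsection{From local colourings to F{\o}lner sets}
The images of the sets $\mathcal D_t$ in $\Gamma$ have neighbourhoods that are larger by a factor $e^{o(t)}$. We need a bounded factor, and we obtain it from a dimension bound.

An \emph{$(s,t)$-colouring} of a metric space is a colouring in which every monochromatic chain with steps at most $s$ has diameter at most $t$. The group $G$ has finite Assouad--Nagata dimension \cite{HP13}. Thus, for some fixed number $m$ of colours, it has an $(s,Cs)$-colouring for every $s\ge1$. All colourings below use these $m$ colours.
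\begin{lem}\label{lem:colour}
There is $C$ such that, for all large $s$, every finite subset of $\Gamma$ has an $(s,Cs)$-colouring.
\end{lem}
\begin{proof}
Pull colourings back by $\varphi$ and translate. This gives $C_1$ such that, for each $K$ and all $s\ge s(K)$, every ball of radius $Ks$ in $\Gamma$ has an $(s,C_1s)$-colouring.

We use the usual union argument from dimension theory \cite{BD08}. Suppose $X$ has an $(s,t)$-colouring and a disjoint set $X'$ has a $(t+2s,t')$-colouring. In a monochromatic $s$-chain of the union, successive points of $X'$ are within $t+2s$ of each other. The union therefore has an $(s,t'+2t+2s)$-colouring. Iteration gives $C_2=C_2(m,C_1)\ge2$ with the following property. If each of $m$ sets has an $(s',C_1s')$-colouring for all $s'\in[s,C_2s]$, their union has an $(s,C_2s)$-colouring.

Now let $s$ be large and suppose that $X\subset\Gamma$ has a $(C_2s,C_2^2s)$-colouring. Each colour class is a union of pieces of diameter at most $C_2^2s$, at mutual distances greater than $C_2s$. Colouring the pieces separately gives the class an $(s',C_1s')$-colouring for every $s'\in[s,C_2s]$. So $X$ has an $(s,C_2s)$-colouring. A finite set has a trivial colouring at every sufficiently large scale, and downward induction finishes the proof.
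\end{proof}

The passage from such colourings to F{\o}lner sets of linear diameter is due to Erschler and Mitrofanov \cite{EM25}. We include the short argument.
\begin{prop}\label{prop:folner}
The group $\Gamma$ is amenable if and only if $G$ is unimodular. In that case, for all large $s$ there is a nonempty $F\subset B(Cs)$ with $|FB(s)|\le C|F|$.
\end{prop}
\begin{proof}
Suppose $G$ is unimodular and put $X=\bar\varphi(\mathcal D_t)$. Then $|X|\ge e^{-o(t)}\vol\mathcal D_t$. Lemma~\ref{lem:model}(3) gives $|XB(t/2L)|\le e^{o(t)}\vol\mathcal D_t$. In a non-amenable group the ratio of these cardinalities would be exponential in $t$. Thus $\Gamma$ is amenable.

Suppose $\Gamma$ is amenable. Take a finite nonempty $X$ with $|XB(s)|\le2|X|$ and a $(2s,Cs)$-colouring of it. Some colour class has at least $|X|/m$ points. Its $2s$-components have disjoint $s$-neighbourhoods, so one of them satisfies $|FB(s)|\le2m|F|$. Translate it to contain the identity.

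The set $\varphi(F)B_G(1)$ has volume at least $e^{-o(s)}|F|$, and its $s/2L$-neighbourhood has volume at most $e^{o(s)}|F|$. This neighbourhood contains the right translates by all elements of $B_G(s/2L)$. The modular function is therefore at most $e^{o(s)}$ on that ball, and so it is trivial.
\end{proof}

From now until the end of Section~\ref{sec:duality} we assume that $G$ is unimodular. Let $\pi$ be the right regular representation, $(\pi(g)f)(x)=f(xg)$. With $F$ as above, let $f_s$ be the function $(s/2-d(\cdot,F))_+$, normalized in $\ell^2(\Gamma)$. Then
\begin{equation}\label{eq:folner}
 \supp f_s\subset B(Cs),\qquad \|\pi(g)f_s-f_s\|_2\le C|g|/s,\qquad
 \|f_s\|_\infty^2\,|\supp(f_s)B(s/2)|\le C.
\end{equation}

\section{From two charts to a height estimate}\label{sec:height}
Let $R\to\infty$ through the integers. Put $Y=\supp f_R$, and let $\nu=f_R^2$, a probability measure on $Y$. Choose $\kappa_R=o(R)$ with $\kappa_R\ge\sqrt R$ that bounds the additive errors of $\varphi$ on $YB(R)$ and of $\bar\varphi$ on $\varphi(Y)B_G(R)$. In this section $r=r(R)$ is any sequence with
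\begin{equation}\label{eq:scale}
 \kappa_R=o(r),\qquad r=o(R).
\end{equation}
Every polynomial in $R$ is then $e^{o(r)}$. The height increment of $g$ at $x$ is
\[
 b(x,g)=h\varphi(xg)-h\varphi(x).
\]
Since the coordinates of $a\in\mathfrak a$ sum to zero, $\|a\|=\sum_j(a_j)_+$ is a norm on $\mathfrak a$.
\begin{prop}\label{prop:height}
There is $C$ such that for every $K$ there is $\eps>0$ with
\[
 (\nu\otimes\nu)\{(x,x'):\|b(x,g)\|\ge C\|b(x',g)\|+r\}\le e^{-\eps r}
\]
for all large $R$ and all $g\in B(Kr)$.
\end{prop}
There is nothing to prove if $E$ is trivial, so in this section we assume $k\ge1$.

\subsection{The volume reached by a path}
A horizontal unit move at height $a$ has size $e^{a_j}$ in the direction $v_j$ when seen from height zero. Moves made at different heights can also be combined into commutators. The resulting volume is measured by the following version of the exponent in \cite{OAI26}.

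Let $\Omega\subset\mathfrak a$ be compact and nonempty. Give $v_j$ the value $\max_{a\in\Omega}a_j$, and give an iterated bracket of the $v_j$ the sum of the values of its letters. Brackets of length one are included. Let $P(\Omega)$ be the largest total value of a basis of $\mathfrak e$ consisting of such brackets. The volume of the symmetric convex hull of boundedly many vectors is comparable to their largest determinant. Hence the brackets of the vectors $\pm M_{ra}v_j$, $a\in\Omega$, have a convex hull of volume comparable to $e^{rP(\Omega)}$.

The function $P$ is monotone, is Lipschitz for the Hausdorff distance, and depends only on the convex hull of $\Omega$. A basis of brackets is a basis of generalized weight vectors, so its weights are $\alpha_1,\dots,\alpha_k$ in some order. Their sum is zero, and thus $P$ is translation invariant. Replacing $\Omega$ by $\Omega\cup(\Omega+a)$ adds $(a_j)_+$ to the value of $v_j$. Subadditivity of the positive part gives
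\begin{equation}\label{eq:strict}
 P(\Omega)+\|a\|\le P\bigl(\Omega\cup(\Omega+a)\bigr)\le P(\Omega)+C\|a\|.
\end{equation}
The function $W(a)=P(\{0,a\})$ is convex, positively homogeneous and piecewise linear. It is symmetric by translation invariance and positive by \eqref{eq:strict}. So it is a norm whose balls are polytopes.

The next lemma is a form of the polynomial-image estimate in \cite{OAI26}.
\begin{lem}\label{lem:image}
Let $\mathsf K_1,\dots,\mathsf K_N$ be symmetric convex bodies in $\mathfrak e$, and let $\mathcal K$ be the convex hull of all iterated brackets of their elements. Let $\Phi:(\mathsf K_1\times\dots\times\mathsf K_N)^k\to E$ be the ordered product of exponentials. The image of $\Phi$ has volume at most $C\vol\mathcal K$. The image of a Borel subset of relative measure $\theta$ has volume at least $C^{-1}\theta^C\vol\mathcal K$. Here $C$ depends only on $N$ and $E$.
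\end{lem}
\begin{proof}
By John's theorem we may replace each body by a centred parallelepiped, with edge vectors $\xi_{ij}$. Among the brackets of the $\xi_{ij}$ choose a basis of maximal determinant. In this basis every bracket has coordinates of modulus at most one. The structure constants are therefore bounded, and $\vol\mathcal K\asymp1$. In exponential coordinates $\Phi$ is now a polynomial map on a fixed cube, with bounded degree and coefficients. This gives the upper bound.

Consider all nilpotent structure constants and all vectors $\xi_{ij}$ obeying these bounds and such that the basis vectors occur among the brackets of the $\xi_{ij}$. They form a compact set. For each such datum, extend the polynomial map for one block of $N$ factors to its whole parameter space, and let $\mathcal M$ be its image. The Zariski closures of $\mathcal M,\mathcal M^2,\dots$ are irreducible and increasing, so they stabilize by the $k$th term. The stable set is closed under multiplication and contains the generating subgroups $\exp(\R\xi_{ij})$. It is thus the whole group. Hence some $k\times k$ Jacobian minor of $\Phi$ is a nonzero polynomial. By compactness its norm can be taken bounded below.

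The set where this minor has modulus at most $t$ has measure at most $Ct^{1/C}$. So the minor has modulus at least $C^{-1}\theta^C$ on half of the given subset. By Fubini we may fix the other variables and keep a slice of relative measure at least $\theta/2$. B\'ezout's theorem bounds the number of nonsingular preimages of a point in that slice. The area formula gives the lower bound.
\end{proof}

\subsection{Comparing two charts}
Call a nonempty set $Z\subset Y$, depending on $R$, \emph{saturated} if $|ZB(R/2)|\le e^{o(r)}|Z|$. A subset of relative size $e^{-o(r)}$ is again saturated. Suppose that $\gamma\in\Gamma$ satisfies $\gamma Z\subset Y$. Near $Z$ we then have two charts
\[
 \varphi_1(x)=\varphi(x),\qquad\varphi_2(x)=\varphi(\gamma x),
\]
each of which is invertible and $L$-bilipschitz up to an error $o(r)$. Saturation allows a walk with random horizontal steps to remain in a given family of paths with probability $e^{-o(r)}$. We count its endpoints in both charts.
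\begin{lem}\label{lem:charts}
Fix $N$ and $\delta>0$, and let $Z,\gamma$ be as above. Let $z_0,\dots,z_N:Z\to\Gamma$ have fibres of size $e^{o(r)}$, with $d(x,z_0(x))=O(r)$ and $d(z_i(x),z_{i+1}(x))\le\delta r$. Suppose that, for $\ell=1,2$, each set $p\varphi_\ell z_i(Z)$ has diameter at most one and
\[
 h\varphi_\ell z_i(x)-h\varphi_\ell z_0(x)=ra_i^\ell+o(r).
\]
Then the sets $\Omega_\ell=\{a^\ell_0,\dots,a^\ell_N\}$ satisfy $|P(\Omega_1)-P(\Omega_2)|\le C\delta$, with $C$ independent of $N$ and $\delta$.
\end{lem}
\begin{proof}
\emph{Horizontal coordinates.} Work first in the second chart. After a left translation we can choose $d_i\in D$ and $y_i(x)\in E$ such that $d_0=1$, $|d_i^{-1}d_{i+1}|_D\le C\delta r$, and $\varphi_2z_i(x)$ is within bounded distance of $y_i(x)d_i$. Put $U_i(t)=d_iU(t)d_i^{-1}$. By unimodularity it has the volume of $U(t)$. For fixed $i$, the sets $y_i(x)U_i(1)$ overlap with multiplicity $e^{o(r)}$. By \eqref{eq:distortion} there is $t=e^{C\delta r}$ with
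\begin{equation}\label{eq:adjacent}
 y_{i'}(x)U_{i'}(1)\subset y_i(x)U_i(t)\qquad(|i-i'|=1).
\end{equation}

\emph{Removing sparse cells.} For each $i$ choose a maximal disjoint family of sets $y_i(x)U_i(t)$. After right multiplication by $d_i$ these sets lie within $O(r)$ of $\varphi_2(Z)$, hence within $o(r)$ of $\varphi_2(ZB(R/2))$. By saturation the family has at most $e^{o(r)}|Z|/\vol U(t)$ members. Partition $Z$ into that many \emph{$i$-cells}, so that $y_i(x')\in y_i(x)U_i(4t)$ whenever $x,x'$ lie in one cell.

Repeatedly delete any cell, for any $i$, with fewer than $\theta\vol U(t)$ remaining points. This removes at most $(N+1)\theta e^{o(r)}|Z|$ points. For a suitable $\theta=e^{-o(r)}$ a nonempty set $Z'$ remains. Put $T_i=y_i(Z')U_i(1)$. By \eqref{eq:adjacent} and the multiplicity bound,
\[
 \vol\bigl(T_{i'}\cap yU_i(6t)\bigr)\ge e^{-o(r)}\vol U(6t)\qquad(y\in T_i,\ |i-i'|=1).
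\]

\emph{Counting endpoints.} Let the index run from $0$ to $N$ and back, $k$ times. Start at a fixed point of $T_0$. On leaving the index $i$, multiply on the right by a uniform random element of $U_i(6t)$. The number of steps is fixed, so with probability $e^{-o(r)}$ the walk is in $T_i$ whenever the index is $i$. Apply Lemma~\ref{lem:image} to the bodies $\Ad_{d_i}\mathsf K(6t)$. The endpoints of the successful walks fill a volume of at least $\exp(rP(\Omega_2)-o(r))$.

It follows that at least $\exp(rP(\Omega_2)-o(r))$ elements $x\in Z'$ have the following property. The point $z_0(x)$ is reached from one fixed point by a chain of points $z_i(x')$, $x'\in Z'$, with the prescribed sequence of indices and with steps at most $C\delta r$.

Introduce horizontal coordinates in the first chart in the same way. A step of such a chain from the index $i$ multiplies the new coordinate by an element of the new $U_i(e^{C\delta r})$. The upper bound in Lemma~\ref{lem:image} and the multiplicity bound allow at most $\exp(rP(\Omega_1)+C\delta r+o(r))$ such elements $x$. The constants depending on $N$ are absorbed in $o(r)$. Thus $P(\Omega_2)\le P(\Omega_1)+C\delta$. Exchanging the charts gives the other inequality.
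\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:height}]
Take $C$ from \eqref{eq:strict}. If the assertion fails for some $K$, then along a subsequence there are $g\in B(Kr)$ whose exceptional sets $\mathcal C\subset Y\times Y$ have measure $e^{-o(r)}$. Put $Z_\gamma=\{x:(x,\gamma x)\in\mathcal C\}$. By \eqref{eq:folner},
\[
 \sum_\gamma|Z_\gamma B(R/2)|\le|YB(R/2)|^2\le e^{o(r)}|\mathcal C|=e^{o(r)}\sum_\gamma|Z_\gamma|.
\]
So some $Z=Z_\gamma$ is saturated.

Let $\Omega$ be a $W$-ball about zero. Take it so large that $r\Omega$ contains all height increments over distance $Kr$ in either chart. For each vertex $a$ of $\Omega$ choose $\tilde a$ in the Lie algebra of $D$ with $h(\exp\tilde a)=a$. A \emph{spoke} at $x$ is the path $\varphi_1(x)\exp(tr\tilde a)$, $0\le t\le1$, pulled back to $\Gamma$ by $\bar\varphi$.

For $x\in Z$ form the following path. Go out and back along every spoke at $x$, follow a fixed geodesic word for $g$, and then go out and back along every spoke at $xg$. Given $\delta>0$, sample this path at finitely many parameters so that the steps are at most $\delta r$. The resulting maps $z_i$ have fibres of size $e^{o(r)}$. Since $Q$ has polynomial growth, we can pass to a subset of $Z$ of relative size $R^{-C}$ on which the diameter hypothesis of Lemma~\ref{lem:charts} holds. Pass also to a subsequence on which the normalized heights converge. Let $b_\ell$ be the limiting normalized increment from $x$ to $xg$ in the chart $\ell$. The definition of $\mathcal C$ gives $\|b_1\|\ge C\|b_2\|+1$.

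Apply Lemma~\ref{lem:charts} to an initial segment of a spoke. In the first chart its heights, measured from its starting point, lie in $[0,a]$. In the second chart its total increment therefore has $W$-norm at most $W(a)+O(\delta)$. Hence, for the whole path, $\Omega_2$ lies within $O(\delta)$ of $\Omega\cup(\Omega+b_2)$. The convex hull of $\Omega_1$ contains $\Omega\cup(\Omega+b_1)$. A second application of the lemma and \eqref{eq:strict} give
\[
 P(\Omega)+\|b_1\|\le P(\Omega_1)\le P(\Omega_2)+O(\delta)\le P(\Omega)+C\|b_2\|+O(\delta).
\]
For small $\delta$ this is a contradiction.
\end{proof}

\section{A Lie model at an intermediate scale}\label{sec:lie}
Proposition~\ref{prop:height} bounds nearly all height increments by a typical one. We now describe the typical increments by means of a finite-dimensional group.

Fix a nonprincipal ultrafilter on the values of $R$. In this section and the next, limits and the symbol $o(\cdot)$ refer to this ultrafilter, and inequalities are asserted for almost all $R$. Given $r$, let $\GG$ be the group of sequences $g=(g_R)$ in $\Gamma$ with $|g_R|=O(r)$. It contains $\Gamma$ as the constant sequences. A limit statement valid for every element of $\GG$ holds uniformly on $B(Kr)$ for each fixed $K$.
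\begin{prop}\label{prop:lie}
There are a sequence $r$ satisfying \eqref{eq:scale}, a Lie group $H$, maps $\rho_R:\Gamma\to H$ with $\rho_R(1)=1$, and a normal subgroup $\Lambda\lhd\Gamma$ with the following properties.
\begin{enumerate}
\item The limit $\rho(g)=\lim\rho_R(g_R)$ exists for $g\in\GG$ and defines a homomorphism $\GG\to H$.
\item For every compact $\mathcal U\subset H$ there is $C$ such that $\rho(g)\in\mathcal U$ implies
\[
 \nu\{x:d_Q(p\varphi(x),p\varphi(xg_R))\le Cr\}\longrightarrow1.
\]
\item The quotient $\Gamma/\Lambda$ is linear over $\R$ and $\rho(\Lambda)=1$. Words of length $O(r)$ in a fixed finite subset of $\Lambda$ have length $o(r)$ in $\Gamma$.
\end{enumerate}
\end{prop}

\subsection{An almost harmonic cocycle}
Let $\mu$ be a symmetric probability with support $S\cup\{1\}$ and $\mu(1)\ge1/2$. Let $X_j=s_1\cdots s_j$ be its random walk. Apply Jensen's inequality to the spectral measure of $f_s$. Since $\langle\pi(g)f_s,f_s\rangle=0$ outside $B(Cs)$, \eqref{eq:folner} gives
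\begin{equation}\label{eq:cautious}
 \Prob(|X_j|\le Cs)\ge\langle\pi(\mu)^jf_s,f_s\rangle\ge(1-C/s^2)^j.
\end{equation}

Identify $Q/[Q,Q]$ with $\R^l$. By infimal convolution in each coordinate, there is a $C$-Lipschitz map $u:\Gamma\to\R^l$ within $O(\kappa_R)$ of the abelianization of $p\varphi$ on $YB(R)$. Put $R'=\sqrt{R\kappa_R}$ and
\[
 \xi=R'f_R\,\bigl(e^{iu_1/R'},\dots,e^{iu_l/R'}\bigr)\in\ell^2(\Gamma;\mathbb C^l).
\]
We regard this Hilbert space as real. The energy $\mathcal E(\xi)=\langle(1-\pi(\mu))\xi,\xi\rangle$ is bounded by \eqref{eq:folner}. In any orthogonal representation one has $\|\pi(g)\zeta-\zeta\|\le C|g|\,\mathcal E(\zeta)^{1/2}$.

We choose $r$ by using the following observation twice. If an interval $[t,t']$ with $t'/t\to\infty$ carries a measure of bounded mass, it has a subinterval whose endpoint ratio tends to infinity and whose mass tends to zero. Call $(1-\lambda)^{-1/2}$ the \emph{wavelength} of a spectral value $\lambda\in[0,1]$.

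First choose such an interval of wavelengths $[t_1,t_2]\subset[\kappa_R,R']$ carrying $o(1)$ of the energy of $\xi$. Let $\xi_0$ be the spectral part of $\xi$ with wavelength greater than $t_2$. Put
\[
 c(g)=\pi(g)\xi_0-\xi_0,\qquad\Theta=\sum_s\mu(s)\,c(s)\otimes c(s).
\]
On Hilbert--Schmidt operators let $T$ be the $\mu$-average of conjugation by $\pi$. Choose a second such interval $[t_3,t_4]\subset[t_1,t_2]$, carrying $o(1)$ of the spectral measure of $\Theta$ for $T$. Set $r=\sqrt{t_3t_4}$ and $n=\lfloor r^2\rfloor$. Then \eqref{eq:scale} holds, and
\begin{equation}\label{eq:harmonic}
 \|c(g)\|\le C|g|,\qquad\|(1-\pi(\mu))\xi_0\|=O(1/t_2)=o(1/r).
\end{equation}

The part of $\xi$ with wavelength less than $t_1$ has norm $O(t_1)=o(r)$. Thus $c(g)=\pi(g)\xi-\xi+o(r)$ for $g\in\GG$. Put $\Delta_g(x)=(u(xg)-u(x))/r$. Since $r=o(R')$ and $R'=o(R)$, Taylor's formula and \eqref{eq:folner} give
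\begin{equation}\label{eq:encode}
 c(g)/r=\iota(\Delta_g)+o(1)\qquad(g\in\GG).
\end{equation}
Here $\iota$ is the linear isometry from $L^2(\nu;\R^l)$ that multiplies the $j$th coordinate by $if_Re^{iu_j/R'}$.

Finally put $\Theta_n=n^{-1}\sum_{j<n}T^j\Theta$. By the choice of $r$, this operator differs by $o(1)$ in Hilbert--Schmidt norm from the part of $\Theta$ with wavelength greater than $t_4$. That part has energy $o(r^{-2})$. Therefore
\begin{equation}\label{eq:commute}
 \|\pi(g)\Theta_n-\Theta_n\pi(g)\|\longrightarrow0\qquad(g\in\GG).
\end{equation}

\subsection{Finite dimension}
A martingale that spreads over many dimensions is unlikely to be near its starting point. On the other hand, \eqref{eq:cautious} says that the random walk stays near its starting point with definite probability. This is the idea of Erschler and Ozawa \cite{EO18}, following \cite{Oz18}. We need a version in which the cocycle varies with the time $n$.

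Let $\mathcal H$ be the ultraproduct of our Hilbert spaces. The group $\GG$ acts on it orthogonally.
\begin{lem}\label{lem:finite}
The vectors $\lim c(s)$, $s\in S$, lie in a finite-dimensional $\GG$-invariant subspace $V$ of $\mathcal H$.
\end{lem}
\begin{proof}
Fix $\eps>0$ and put $A=(\Theta_n+\eps)^{-1}$ and $a=\lim\tr(A\Theta)$. We show that $a$ is bounded independently of $\eps$. We may assume $a>0$. By \eqref{eq:cautious}, $\Prob(|X_j|>Kr)\le C/K^2$ for $j\le n$. Hence \eqref{eq:commute} shows that the bounded quantities $\|[A,\pi(X_j)]\|$ tend to zero in probability, uniformly for $j\le n$.

The increments of $c(X_j)$ are $I_j=\pi(X_j)c(s_{j+1})$. They are bounded, and by \eqref{eq:harmonic} their conditional means are $o(1/r)$. For $j\le n$ the process $c(X_j)$ is thus within $o(r)$ of a martingale. This gives $\Ex\|c(X_j)\|^4=O(n^2)$ and
\begin{equation}\label{eq:covariance}
 \Ex\langle c(X_j),v\rangle^2\le n\langle\Theta_nv,v\rangle+o(n)\|v\|^2 .
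\end{equation}
Expand
\[
 \langle Ac(X_n),c(X_n)\rangle=\sum_{j<n}\langle AI_j,I_j\rangle+2\sum_{j<n}\langle Ac(X_j),I_j\rangle.
\]
By almost commutation and the law of large numbers, the first sum is $an+o(n)$ in probability. The conditional means in the second sum contribute $o(n)$ in $L^1$.

For the remaining martingale, note that $\pi(X_j)^{-1}c(X_j)=-c(X_j^{-1})$ and that $X_j^{-1}$ has the law of $X_j$. Its second moment is therefore at most
\begin{align*}
 \sum_{j<n}\Ex\langle Ac(X_j),I_j\rangle^2
 &=\sum_{j<n}\sum_s\mu(s)\,\Ex\langle c(X_j),Ac(s)\rangle^2+o(n^2)\\
 &\le n^2\tr(A\Theta_nA\Theta)+o(n^2)\le an^2+o(n^2).
\end{align*}
We used \eqref{eq:covariance} and $A\Theta_nA\le A$. Chebyshev's inequality gives
\[
 \Prob\bigl(\langle Ac(X_n),c(X_n)\rangle\le an/2\bigr)\le16/a+o(1).
\]

For a lower bound, expand $c(g)$ along a geodesic word and use \eqref{eq:commute}. This gives $\|A^{1/2}c(g)\|\le|g|(C_1\sqrt a+o(1))$ on $B(r)$, where $C_1$ depends only on $\mu$. The event above thus occurs whenever $|X_n|\le r/2C_1$. By \eqref{eq:cautious} its probability is bounded below independently of $\eps$. Hence $a\le C$.

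Almost commutation also gives $\tr(A\Theta_n)=a+o(1)$. So the number of eigenvalues of $\Theta_n$ exceeding $\eps$ is bounded independently of $\eps$. The operator $\lim\Theta_n$ on $\mathcal H$ therefore has finite rank. Its range $V$ is invariant by \eqref{eq:commute}. Finally $\mu(s)\lim\langle Ac(s),c(s)\rangle\le a$, so the component of $\lim c(s)$ orthogonal to $V$ has squared norm at most $C\eps$. Let $\eps\to0$.
\end{proof}

\subsection{Recovering the nilpotent coordinates}
A Lipschitz path in a Carnot group is determined by its starting point and its abelianization. The first layer therefore determines the entire displacement in $Q$.
\begin{proof}[Proof of Proposition~\ref{prop:lie}]
\emph{The first layer.} Represent $V$ by subspaces $V_R$, identified with $V$ by orthonormal bases. The vectors $\pi(g)c(s)$ are within $o(1)$ of $V_R$, uniformly for $g\in B(Kr)$. Thus $\mathbf c(g)=\lim c(g)/r$ is a cocycle on $\GG$ with values in $V$.

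Choose $g_1,\dots,g_q\in\GG$ whose images form a basis of the invariant subspace spanned by $\mathbf c(\GG)$. Define a linear map $J_x:V\to\R^l$ by $J_x\mathbf c(g_i)=\Delta_{g_i}(x)$, and by zero on the orthogonal complement. These maps are uniformly bounded. By \eqref{eq:encode}, for each $g\in\GG$ we have $\Delta_g(x)-J_x\mathbf c(g)\to0$ in $\nu$-probability.

Right translation by $g$ changes $\nu$ by $o(1)$ in total variation. The two cocycle identities then give $J_{xg}-J_x\pi(g)\to0$ in probability. Let $\mathcal J$ be the support of the limiting law of $J_x$. It is compact and invariant under the closure $\mathcal O$ of $\pi(\GG)$ in the orthogonal group of $V$.

\emph{The higher layers.} By Pansu's theorem \cite{Pa83}, the groups $Q$ with metrics divided by $r$ converge to a Carnot group $Q_\infty$ with first layer $\R^l$. Let $\mathbb F$ be the free nilpotent Lie group on $V$ of the same step. Each $J\in\mathcal J$ extends to a homomorphism $J^\sharp:\mathbb F\to Q_\infty$. The closed normal subgroup $\mathbb F_0=\bigcap_{J\in\mathcal J}\ker J^\sharp$ is $\mathcal O$-invariant. Put $H=(\mathbb F/\mathbb F_0)\rtimes\mathcal O$.

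Let $w$ be a sequence of words of length $O(r)$ representing $g\in\GG$, with prefixes $w_t$, $0\le t\le1$. The curve $\mathbf c(w_t)$ in $V$ is Lipschitz. Let $\Sig(w)\in\mathbb F$ be the endpoint of its horizontal lift from the identity. For any choice of points $x\in Y$, the rescaled paths $p\varphi(x)^{-1}p\varphi(xw_t)$ converge to a Lipschitz, hence horizontal, curve in $Q_\infty$. Its abelianization is the limit of $\Delta_{w_t}(x)$. Applying the first-layer statement at increasingly fine finite sets of times gives, after rescaling,
\begin{equation}\label{eq:signature}
 p\varphi(x)^{-1}p\varphi(xg)=J_x^\sharp\Sig(w)+o(1)\quad\text{in probability}.
\end{equation}
So the class of $\Sig(w)$ modulo $\mathbb F_0$ depends only on $g$. Concatenation of words shows that $\rho(g)=(\Sig(w)\mathbb F_0,\pi(g)|_V)$ is a homomorphism. Equation~\eqref{eq:signature} and compactness of $\mathcal J$ give (2).

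To define $\rho_R(g)$, choose a geodesic word for $g$ and project the values of $c/r$ on its prefixes to $V_R$. Lift the resulting polygon horizontally. For the second coordinate take an element of $\mathcal O$ nearest to the compression of $\pi(g)$ to $V_R$. Horizontal lifting is continuous under uniform convergence of curves of bounded length. This proves (1).

\emph{The subgroup $\Lambda$.} The formula $v\mapsto\pi(g)v+\lim c(g)$ defines an affine action of $\Gamma$ on $V$. Let $\Lambda$ be its kernel. Then $\Gamma/\Lambda$ is linear and $\rho(\Lambda)=1$.

Let $w$ be a word of length $O(r)$ in a fixed finite subset of $\Lambda$. Since $\|c\|=o(1)$ on that subset, the curve $\mathbf c(w_t)$ is constant. Cut $w$ into a fixed number of pieces of $\Gamma$-length at most $\delta r$. By \eqref{eq:signature} there is $x\in Y$ at which all the corresponding prefixes have displacement $o(r)$ in $Q$. Lemma~\ref{lem:model}(1) gives $|w|\le C\delta r+o(r)$. Since $\delta$ is arbitrary, (3) follows.
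\end{proof}

The last argument used only boundedly many points of a path. The exponential bound in Proposition~\ref{prop:height} allows exponentially many.
\begin{prop}\label{prop:confine}
For every $K\ge1$ and every compact $\mathcal U\subset H$ there are $K'\ge K$ and $\eps>0$ with the following property. Let $1=g_0,g_1,\dots,g_N$ be a path with $N\le e^{\eps r}$, with $g_i^{-1}g_{i+1}\in B(Kr)$, and with $\rho_R(g_i)\in\mathcal U$ for all $i$. Then the path lies in $B(K'r)$.
\end{prop}
\begin{proof}
Leave $K'$ to be chosen. Consider $g\in B((K+K')r)$ with $\rho_R(g)\in\mathcal U$. By Proposition~\ref{prop:lie}(2), its displacement in $Q$ is at most $Cr$ on a set of measure at least $1/2$. By Proposition~\ref{prop:height}, we then have $\|b(x,g)\|\le C'r$ outside a set of measure $2e^{-2\eps r}$. The number $\eps\in(0,1]$ depends on $K+K'$, but $C$ and $C'$ depend only on $\mathcal U$.

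Suppose $g_i$ is the first point outside $B(K'r)$. A union bound gives $x$ at which $g_0,\dots,g_i$ all have height increment at most $C'r$, and at which $g_i$ has displacement at most $Cr$ in $Q$. Apply Lemma~\ref{lem:model}(1) to the path $\varphi(x)^{-1}\varphi(xg_j)$, $j\le i$. We get $|g_i|\le C''Kr$ with $C''$ depending only on $\mathcal U$. Take $K'>C''K$.
\end{proof}

\section{Escape norms and iterated commutators}\label{sec:escape}
The error in the approximate homomorphism is only $o(1)$, so $\rho_R$ cannot detect exponentially small motions directly. We measure them instead by the time that powers take to leave a neighbourhood of the identity. The two lemmas below adapt Gleason's convolution argument \cite{Gl52}, in the form used by Breuillard, Green and Tao \cite[Section~8]{BGT12}. Propositions~\ref{prop:folner} and~\ref{prop:confine} take the place of small doubling.

\subsection{Products and commutators}
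Give $H$ a proper left-invariant metric $d_H$ that is Riemannian near the identity. Put
\[
 \lambda(g)=\max\{d_H(1,\rho_R(g)),\,d_H(1,\rho_R(g^{-1}))\}.
\]
For fixed $K$ and $g,g',y\in B(Kr)$ we have
\[
 \lambda(gg')\le\lambda(g)+\lambda(g')+o(1),\qquad\lambda(y^{-1}gy)\le C_K\lambda(g)+o(1).
\]
Fix $\eta<1/20$ so small that $d_H(1,a^i)\le20\eta$ for $1\le i\le j$ implies $d_H(1,a)\le40\eta/j$.

We apply Proposition~\ref{prop:confine} with $\mathcal U$ the closed unit ball, and write $K'$ for the radius it assigns to $K$. Only finitely many values of $K$ occur in the proof of Proposition~\ref{prop:nilpotent}, and they do not depend on $\eps$. Fix $\eps$ valid for all of them and put $N=\lfloor e^{\eps r}\rfloor$. The \emph{escape norm} is
\[
 \|g\|=1/\min\bigl(\{N\}\cup\{i\ge1:\lambda(g^i)>\eta\}\bigr).
\]
It is symmetric and lies in $[1/N,1]$.

Suppose $g\in B(Kr)$, $j\le N$, and $\lambda(g^i)\le20\eta$ for $0\le i<j$. These powers lie in $B(K'r)$. Applying the choice of $\eta$ to $\rho(g^i)$ gives
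\begin{equation}\label{eq:powers}
 \lambda(g^i)\le Ci/j+o(1)\quad(0\le i<j),\qquad\text{and hence}\qquad\|g\|\le C/j.
\end{equation}
Taking $j=1/\|g\|$ and conjugating, we obtain
\begin{equation}\label{eq:conjugate}
 \|y^{-1}gy\|\le C_K\|g\|\qquad(g,y\in B(Kr)).
\end{equation}

Let $\ell_K(g)$ be the minimum of $\sum\|g_i\|$ over all factorizations of $g$ into elements $g_i\in B(Kr)$. Let $\tau_K$ be the minimum of $1$ and of the numbers $\ell_K(g)$ with $\lambda(g)>\eta$. A factorization of total norm less than $\tau_K$ has fewer than $N$ factors, and all its prefixes satisfy $\lambda\le\eta$. Therefore
\begin{equation}\label{eq:small}
 \ell_K(g)<\tau_K\quad\Longrightarrow\quad\lambda(g)\le\eta\ \text{ and }\ g\in B(K'r).
\end{equation}
\begin{lem}\label{lem:product}
The number $\tau_K$ is bounded below by a positive constant independent of $R$.
\end{lem}
\begin{proof}
Write $\tau=\tau_K$ and allow constants to depend on $K$. We may assume $41\tau\le1$.

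\emph{A slowly varying probability.} Inverting the set in Proposition~\ref{prop:folner} gives $F\subset B(Cr)$ with $|B(K'r)F|\le C|F|$. Its image under $\rho_R$ lies in a fixed compact set. Pass to a subset of definite relative size with small image, and translate on the right. We may then assume $\lambda\le\eta$ on $F$.

Let $\psi$ be the probability proportional to $(\tau-\min_{f\in F}\ell_K(yf^{-1}))_+$. By \eqref{eq:small}, its support lies in $B(K'r)F$, and $\lambda\le3\eta$ there. The normalizing constant is at least $\tau|F|$. Thus
\begin{equation}\label{eq:psi}
 \sum_y|\psi(gy)-\psi(y)|\le C\|g\|/\tau\qquad(g\in B(Kr)).
\end{equation}
For any $\beta:\Gamma\to[0,1]$, the convolution $\Phi(z)=\sum_y\psi(y)\beta(y^{-1}z)$ satisfies
\begin{multline}\label{eq:second}
 \Phi(gg'z)-\Phi(g'z)-\Phi(gz)+\Phi(z)\\
 =\sum_y\bigl(\psi(gy)-\psi(y)\bigr)\bigl(\beta(y^{-1}g'z)-\beta(y^{-1}z)\bigr).
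\end{multline}

\emph{Improving the first difference.} Take $\beta=\min(1,(\lambda-4\eta)_+/\eta)$. Then $\Phi(1)=0$. Also $\Phi(z)=1$ when $z\in B((K+K')r)$ and $\lambda(z)>9\eta$.

Fix $\delta\in(0,1)$. Let $g\in B(Kr)$, $z\in B(K'r)$ and $j=\lceil\delta/\|g\|\rceil$. For $i<j$, \eqref{eq:powers} gives $\lambda(z^{-1}g^iz)\le C\delta$. With $g'=g^i$, the right side of \eqref{eq:second} therefore has modulus at most $C\delta\|g\|/\tau$. Average over $0\le i<j$. The first two terms on the left telescope, and we get
\[
 |\Phi(gz)-\Phi(z)|\le\|g\|\,(1/\delta+C\delta/\tau).
\]

\emph{Leaving the neighbourhood.} Take $g_*$ with $\ell_K(g_*)=\tau$ and $\lambda(g_*)>\eta$. Repeat a minimal factorization of $g_*$ exactly $41$ times. The resulting word has at most $N$ factors. Its suffixes lie in $B(K'r)$ as long as they satisfy $\lambda\le9\eta$, by Proposition~\ref{prop:confine} applied to their inverses. They cannot all satisfy this bound, since that would give $d_H(1,\rho(g_*))\le40\eta/41$.

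Sum the first-difference estimate up to the first suffix with $\lambda>9\eta$. This gives $1\le41(\tau/\delta+C\delta)$. A sufficiently small fixed $\delta$ proves the lemma.
\end{proof}

\begin{lem}\label{lem:commutator}
For $g,g'\in B(Kr)$, the commutator $[g,g']=gg'g^{-1}g'^{-1}$ satisfies
\[
 \|[g,g']\|\le C_K\bigl(\|g\|\,\|g'\|+1/N\bigr).
\]
\end{lem}
\begin{proof}
Keep $\psi$ from the preceding proof. Choose $K_1$ with $B(Kr)\supp\psi\subset B(K_1r)$, and put $K_2=K+2K_1$. This time take
\[
 \beta(z)=\min\Bigl(1,\ \min_{y'\in\supp\psi}\ell_{K_2}(zy')/\tau_{K_2}\Bigr).
\]
Again $\Phi(1)=0$. If $\Phi(z)<1$, then $\ell_{K_2}(y^{-1}zy')<\tau_{K_2}$ for some $y,y'\in\supp\psi$. Hence $\lambda(z)\le8\eta$ by \eqref{eq:small}.

For $y\in B(K_1r)$ and any $z$, Lemma~\ref{lem:product} and \eqref{eq:conjugate} give
\[
 |\beta(y^{-1}g'z)-\beta(y^{-1}z)|\le\|y^{-1}g'y\|/\tau_{K_2}\le C\|g'\|.
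\]
By \eqref{eq:psi}, the expression \eqref{eq:second} has modulus at most $C\|g\|\|g'\|$. Subtract the same expression with $g,g'$ exchanged. We obtain $|\Phi([g,g']z)-\Phi(z)|\le C\|g\|\|g'\|$ for every $z\in\Gamma$. Thus $\lambda([g,g']^i)\le8\eta$ whenever $Ci\|g\|\|g'\|<1$. Now apply \eqref{eq:powers}.
\end{proof}

\subsection{Elementary amenability}
Taking a commutator with a generator roughly doubles the word length and greatly reduces the escape norm. After about $\eps r$ steps the norm is $O(1/N)$, while the word length is still within the range of Proposition~\ref{prop:confine}.

We use the finitary form of Gromov's theorem due to Shalom and Tao \cite{ST10}. For every $d$ there is $j_0(d)$ with the following property. If a finite symmetric set $X\ni1$ in a group satisfies $|X^j|\le j^d$ for some $j\ge j_0(d)$, then $\langle X\rangle$ is virtually nilpotent.
\begin{prop}\label{prop:nilpotent}
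Every finitely generated subgroup of $\Lambda$ has a virtually nilpotent normal subgroup with nilpotent quotient. In particular $\Gamma$ is elementary amenable.
\end{prop}
\begin{proof}
Let $\Sigma\subset\Lambda$ be finite and symmetric, with $1\in\Sigma$. Since $\rho(\Sigma)=1$, the number $\theta=\max_{s\in\Sigma}\|s\|$ tends to zero. By Proposition~\ref{prop:lie}(3), $\Sigma^j\subset B(r)$ whenever $j=O(r)$.

\emph{Commutators of large weight.} Put $q=\lfloor\eps r\rfloor$, so that $2^q\le N$. For $1\le j\le q$ define
\[
 \Sigma_1=\Sigma,\qquad\Sigma_{j+1}=\{[s,x]^{\pm1}:s\in\Sigma,\ x\in\Sigma_j\},\qquad
 Z_j=\{wxw^{-1}:x\in\Sigma_j,\ w\in\Sigma^{q-j}\}.
\]
Then $Z_1\subset B(r)$, $\Sigma_j\subset Z_j$ and $Z_{j+1}\subset Z_jZ_j$. Let $K$ be the radius that Proposition~\ref{prop:confine} assigns to steps in $B(r)$. With $C$ from Lemma~\ref{lem:commutator}, put $\theta_j=(C\theta)^{j-1}\theta+2C/N$. We claim that $Z_j\subset B(Kr)$, and that $\|x\|\le\theta_j$ for $x\in\Sigma_j$.

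The case $j=1$ is clear. Assume the claim up to $j$. Lemma~\ref{lem:commutator} gives the norm bound on $\Sigma_{j+1}$. An element of $Z_{j+1}$ is a product of $2^j$ elements of $Z_1$. Each prefix of this product can be regrouped into at most two elements from each $Z_i$, $i\le j$. By \eqref{eq:conjugate} its $\ell_K$-length is $O(\sum_{i\le q}\theta_i)=o(1)$. Lemma~\ref{lem:product} and \eqref{eq:small} give $\lambda\le\eta$ on all the prefixes. Proposition~\ref{prop:confine}, with steps in $B(r)$, now gives $Z_{j+1}\subset B(Kr)$. This proves the claim. Since $\theta\to0$, we have $\theta_q=O(1/N)$.

\emph{The normal closure.} Fix $M$ and put $J=\lceil Mr\rceil$. For $0\le j\le J$ let
\[
 Y_j=\{wxw^{-1}:x\in\Sigma_q,\ w\in\Sigma^j\}.
\]
These sets are symmetric, contain $1$, and lie in $B((K+2)r)$. Their elements have norm $O(1/N)$ by \eqref{eq:conjugate}. Lemma~\ref{lem:product} and \eqref{eq:small} give $\delta>0$ and $C_1$, independent of $M$, with
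\begin{equation}\label{eq:growth}
 \bigl|Y_J^{\lfloor\delta N\rfloor}\bigr|\le e^{C_1r}.
\end{equation}

We now use Milnor's counting argument \cite{Mi68}. Suppose that for each $1\le j\le J$ there is $y_j\in Y_j\setminus\langle Y_{j-1}\rangle$. The $2^J$ products $y_1^{\epsilon_1}\cdots y_J^{\epsilon_J}$ with $\epsilon_j\in\{0,1\}$ are then distinct. For $M\log2>C_1$ this contradicts \eqref{eq:growth}. So $\langle Y_{j-1}\rangle=\langle Y_j\rangle$ for some $j$. This subgroup is normal in $\langle\Sigma\rangle$. It contains $\Sigma_q$, so the quotient is nilpotent.

The right side of \eqref{eq:growth} is at most $\lfloor\delta N\rfloor^d$ for a fixed $d$, and $N\to\infty$. By the theorem of Shalom and Tao, $\langle Y_j\rangle$ is virtually nilpotent for almost all $R$. A single such $R$ proves the first assertion.

Thus $\Lambda$ is a directed union of elementary amenable groups. The quotient $\Gamma/\Lambda$ is finitely generated, linear and amenable. It is virtually solvable by the Tits alternative \cite{Ti72}.
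\end{proof}

\section{Finiteness and duality}\label{sec:duality}
It remains to exclude elementary amenable groups such as lamplighter groups and $\mathrm{BS}(1,2)$. For quasi-isometries, finiteness properties and cohomology with compact supports pass directly from $G$ to $\Gamma$. Here a filling at scale $s$ transfers only with simplices of size $o(s)$, and we must iterate. In degree one this is Cornulier's argument for finite presentability \cite{Co19}; compare also \cite{Ri03}.

For a metric space $X$, let $C_j(X)$ be the free abelian group on $X^{j+1}$, with the usual boundary. The \emph{mesh} of a chain is the largest diameter of its tuples. We use two facts about $G$, with constants depending on the degree and with $1\le t\le s$.
\begin{itemize}
\item[(F1)] A reduced cycle of mesh at most $t$ in $B_G(s)$ bounds a chain of mesh at most $Ct$ in $B_G(Cs)$.
\item[(F2)] Let $t\le s/C$ and $s\le s'$. Consider the rational $j$-chains of mesh at most $t$ in $B_G(s')$ whose boundaries are supported outside $B_G(s)$. They map linearly to $H_j(G,G\setminus\{1\};\Q)$. Every chain in the kernel is $\partial y+z'$, where $y,z'$ have mesh at most $Ct$ and lie in $B_G(Cs')$, and $z'$ is supported outside $B_G(s/C)$.
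\end{itemize}
To prove them, use Lemma~\ref{lem:model}(2) to realize tuples as singular chains, by induction on the degree. Each realization lies within $C(1+\diam)$ of its tuple. Taking vertices returns a chain homotopic to the original one, through tuples of mesh $O(t)$ at distance $O(t)$. The convex set $\mathcal D_{Cs}$ is contractible. The pair $(\mathcal D_{Cs'},\mathcal D_{Cs'}\setminus\mathcal D_{s/C})$ has the homology of $(G,G\setminus\{1\})$. In both cases homology can be computed with singular simplices of diameter $O(t)$, which gives (F1) and (F2).

\begin{lem}\label{lem:subdivide}
For every $j$ there are $M$ and a $\Gamma$-equivariant chain map $\sigma$ from $C_{\le j}(\Gamma)$ to itself, equal to the identity in degree zero, with the following property. For every tuple $\tau$, the chain $\sigma\tau$ has mesh at most $M$ and lies within $M(1+\diam\tau)$ of $\tau$. Consequently $\Gamma$ has type $\mathrm{FP}_\infty$.
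\end{lem}
\begin{proof}
Suppose $\sigma$ has been defined through degree $j$. Coning gives a chain homotopy from $\sigma$ to the identity. On a tuple $\tau$ it uses only the vertices of $\tau$ and those of the images of its faces. Thus, if a cycle $z$ has mesh at most $t$, then $z-\sigma z$ bounds a chain of mesh $O(1+t)$ within $O(1+t)$ of $z$.

We show by induction on $s=\diam\tau$ that, for $\tau$ of degree $j+1$, the cycle $z=\sigma\partial\tau$ bounds a chain of mesh at most $M'$ within $M'(1+s)$ of $\tau$. Translate $\tau$ to contain the identity. Push $z$ to $G$, apply (F1), pull back, and add the prism between $z$ and $\bar\varphi\varphi z$. For $s$ greater than some $s_0$ this gives $z=\partial y$, where $y$ has mesh at most $s/2$ and lies in $B(C_1s)$. Neither $s_0$ nor $C_1$ depends on $M'$.

For $s\le s_0$ a cone is a suitable filling if $M'$ is large. For $s>s_0$, apply the induction hypothesis to the tuples of $y$. This fills $\sigma z=\sigma\partial y$ with mesh at most $M'$ within $C_1s+M'(1+s/2)$ of $\tau$. The first paragraph fills $z-\sigma z$. For large $M'$ the induction closes. Define $\sigma\tau$ to be this filling on orbit representatives, and extend equivariantly.

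The subcomplexes of bounded mesh consist of finitely generated free $\Z\Gamma$-modules and exhaust a resolution of $\Z$. If a reduced cycle $z$ has mesh at most $t$, write $z=\partial y$ with $y$ arbitrary. Then $z=(z-\sigma z)+\partial\sigma y$ bounds a chain whose mesh depends only on $t$ and the degree. Brown's criterion \cite{Br87} gives type $\mathrm{FP}_\infty$.
\end{proof}

\begin{lem}\label{lem:cohomology}
The space $H^j(\Gamma;\Q\Gamma)$ vanishes for $j\ne\dim G$, and has dimension at most one for $j=\dim G$.
\end{lem}
\begin{proof}
A class is represented by a cocycle $a$ on tuples with finite support on each $\Gamma$-orbit. Replace it by the cohomologous cocycle $a\circ\sigma$. Lemma~\ref{lem:subdivide} then gives
\begin{equation}\label{eq:support}
 a(\tau)\ne0\quad\Longrightarrow\quad\tau\subset B\bigl(C(1+\diam\tau)\bigr).
\end{equation}
Since $\Gamma$ has type $\mathrm{FP}_\infty$, the dual of $H^j(\Gamma;\Q\Gamma)$ is $H_j(\Gamma;\Q^\Gamma)$. This is the homology of possibly infinite rational chains of bounded mesh. Take finitely many independent classes, with representatives satisfying \eqref{eq:support}. Let $\mathcal Z$ be the span of a dual family of cycles.

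For $z\in\mathcal Z$, let $z_s$ be the part of $z$ whose tuples have first vertex in $B(s)$. For large $s$, the chain $\varphi z_s$ has mesh $o(s)$, and its boundary is supported outside $B_G(s/2L)$. Thus (F2) defines a linear map $\mathcal Z\to H_j(G,G\setminus\{1\};\Q)$.

Let $z$ be in its kernel. Pull the decomposition in (F2) back to $\Gamma$ and add the prisms on $z_s$ and $\partial z_s$. We get $z=\partial y+z'$, where $y$ is finite, and $z'$ has mesh $o(s)$ and is supported outside $B(s/C)$. These bounds are uniform on $\mathcal Z$. For large $s$, \eqref{eq:support} shows that all our cocycles vanish on $z$. So $z=0$ and the map is injective. Since $G$ is a manifold, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Conditions (1) and (2) are equivalent by Proposition~\ref{prop:folner}, and (3) implies (2). Assume (1). By Proposition~\ref{prop:nilpotent} and Lemma~\ref{lem:subdivide}, $\Gamma$ is elementary amenable of type $\mathrm{FP}_\infty$. By Kropholler's theorems, such a group has a finite-index subgroup $\Gamma'$ that is a torsion-free solvable duality group \cite{Kr86,Kr93}; see \cite{KMN09} and \cite[Theorem~1.1]{MN10}.

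Its dualizing module $I$ is nonzero, torsion-free as an abelian group, and finitely generated over $\Z\Gamma'$. By Lemma~\ref{lem:cohomology} and Shapiro's lemma, the duality dimension is $\dim G$ and $I$ has rank one. So $I\subset\Q$ and $\Gamma'$ acts by rational scalars. If some scalar were different from $\pm1$, then $I=\ell I$ for a prime $\ell$. Duality would give
\[
 \Z/\ell=H^0(\Gamma';\Z/\ell)\cong H_{\dim G}(\Gamma';I/\ell I)=0,
\]
which is absurd. Hence $I$ is finitely generated as an abelian group, and $I\cong\Z$.

Thus $\Gamma'$ is a solvable Poincar\'e duality group. It is polycyclic by Bieri's theorem \cite{Bi72}. Its Hirsch length equals its cohomological dimension, which is $\dim G$.
\end{proof}

\section{Consequences for polycyclic groups and lattices}\label{sec:applications}
Theorem~\ref{thm:A} can be applied to two groups with the same Lie model. This removes the model from the statement.
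\begin{maincor}\label{cor:B}
\leavevmode
\begin{enumerate}
\item[(a)] A finitely generated group SBE to a virtually polycyclic group is virtually polycyclic and has the same Hirsch length.
\item[(b)] A finitely generated group is virtually polycyclic if and only if it is amenable and SBE to a connected Lie group.
\end{enumerate}
\end{maincor}
\begin{proof}
A virtually polycyclic group has a finite-index subgroup that is a uniform lattice in a simply connected solvable Lie group \cite[Theorem~4.28]{Ra72}. Every connected Lie group is quasi-isometric to a simply connected real-triangulable group $G$ \cite{Co08}. Theorem~\ref{thm:A} now gives (b). For (a), apply the theorem first to the given virtually polycyclic group. This shows that its model $G$ is unimodular and that $\dim G$ is its Hirsch length. Then apply the theorem to the other group.
\end{proof}
\begin{maincor}\label{cor:C}
A finitely generated group SBE to $\Sol$ has a finite-index subgroup isomorphic to a lattice in $\Sol$. In particular it is quasi-isometric to $\Sol$.
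\end{maincor}
\begin{proof}
By Theorem~\ref{thm:A} the group is virtually polycyclic of Hirsch length three. So it is virtually a lattice in a simply connected unimodular solvable Lie group of dimension three. It has exponential growth, since subexponential growth is an SBE invariant \cite{Co19}. The only such Lie group of exponential growth is $\Sol$.
\end{proof}
Both directions in Corollary~\ref{cor:B}(b) involve amenability in an essential way, since a closed hyperbolic surface group is quasi-isometric to the affine group of the line. When $G$ is non-unimodular, Theorem~\ref{thm:A} says only that a finitely generated group SBE to $G$ is non-amenable.

\end{document}
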